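\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A sublinear bound for the number of centers]{An optimal sublinear bound for the number of log canonical centers and compatibly split subvarieties}
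\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a projective log Calabi--Yau pair of dimension $m$ in characteristic zero, and let $L$ be any ample Cartier divisor. We prove that $(X,\Delta)$ has at most $C_m(L^m)^{(m-1)/(m+1)}$ log canonical centers. The exponent is optimal for centers of every dimension. For toric pairs, this is Andrews' theorem on the vertices of a lattice polytope, together with its extension to all faces. In characteristic $p>0$, we prove the same bound for the compatibly split subvarieties of a Frobenius splitting that admits a compatible flag. For such splittings, and for pairs with maximal boundary, we also give bounds in terms of spaces of sections. For instance, the classical bound $h^0(X,L)$ on the number of compatibly split points improves to $C_m h^0(X,L)^{(m-1)/(m+1)}$.
\end{abstract}

\maketitle

\section{Introduction}

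We determine how fast the number of special subvarieties of a polarized variety $(X,L)$ can grow with the degree when the dimension $m$ is fixed. Two kinds of special subvarieties are considered:
\begin{itemize}
\item the log canonical centers of a log Calabi--Yau pair $(X,\Delta)$ in characteristic zero;
\item the subvarieties compatible with a given Frobenius splitting in characteristic $p>0$.
\end{itemize}

Both collections are finite; for the second, see \cite{KM,Sch}. Schwede and Tucker \cite{ST} proved that each has at most $\binom{n}{d+1}$ members of dimension $d$, provided that $L$ gives a projectively normal embedding and $n=h^0(X,L)$. Binomial bounds of the same shape hold for multiplicities \cite{Hel,HW}. The bound of \cite{ST} is attained by the coordinate subspaces of $\bP^{n-1}$, whose dimension grows with $n$.

In fixed dimension, toric varieties suggest a much smaller answer. Put
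\[
\alpha=\frac{m-1}{m+1}.
\]
Andrews \cite{And} showed that an $m$-dimensional lattice polytope of volume $V$ has $O(V^\alpha)$ vertices, and the same is true of its faces of all dimensions; see \cite{BaL}. Our principal result is that this inequality holds for every log Calabi--Yau pair. Below, $C_m$ denotes a constant depending only on $m$.

\medskip
\noindent{\bf Theorem \ref{ThmLC}.}
{\it Let $(X,\Delta)$ be a log Calabi--Yau pair of dimension $m$ in characteristic zero, and let $L$ be an ample Cartier divisor.
\begin{enumerate}
\item[(a)] $(X,\Delta)$ has at most $C_m(L^m)^\alpha$ log canonical centers.
\item[(b)] If $(X,\Delta)$ has maximal boundary, then at most $C_m\sum_{j=1}^{d+1}h^0(X,jL)^\alpha$ of them have dimension $d$.
\end{enumerate}}
\medskip

\noindent The constant does not depend on the singularities of $X$, on the coefficients of $\Delta$, or on the index of $K_X+\Delta$. Maximal boundary means coregularity zero; see Definition \ref{DefMax}.

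In positive characteristic we prove the following. A \emph{compatible flag} is a chain of compatibly split subvarieties, one of each dimension, each regular at the generic point of the next smaller one. The standard splittings of toric, flag and Schubert varieties have compatible flags.

\medskip
\noindent{\bf Theorem \ref{ThmSplit}.}
{\it Let $\theta$ be a Frobenius splitting of an $m$-dimensional projective variety $X$, and let $L$ be an ample Cartier divisor. For $d<m$, let $N_d$ be the number of compatibly split subvarieties of dimension $d$. Then $N_d\le\sum_{j=1}^{d+1}h^0(X,jL)$. If $\theta$ has a compatible flag, then
\[
\sum_{d<m}N_d\le C_m(L^m)^\alpha
\qquad\text{and}\qquad
N_d\le C_m\sum_{j=1}^{d+1}h^0(X,jL)^\alpha .
\]}

\noindent For projectively normal $L$, the last bound is $O(n^{(d+1)\alpha})$, while the binomial bound has order $n^{d+1}$. It was asked in \cite{ST} whether the binomial bound holds for all ample $L$. It does not (Remark \ref{RemQuestion}), and the theorem provides a substitute. We do not know whether the sublinear bounds hold for splittings without a compatible flag.

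The exponent $\alpha$ cannot be lowered in any of these statements, for any $d$; see Example \ref{ExToric}. As far as we know, sublinear bounds were previously available only when the subvarieties in question are indexed by faces of a lattice polytope.

Both theorems follow from one technical result, Theorem \ref{ThmMain}. We use a valuation to turn sections of $jL$ into lattice points, as in the theory of Newton--Okounkov bodies \cite{KK,LM}. For a suitable valuation, the centers of a given dimension yield points in convex position. These points need not span a full-dimensional polytope, so Andrews' theorem does not apply directly. We first use the Freiman--Bilu theorem to place them in boundedly many boxes.

In characteristic $p$, convex position comes from applying the splitting to leading terms, an idea we take from Knutson \cite{Knu}. In characteristic zero, we use an injectivity theorem to construct a replacement for the splitting (Lemma \ref{LemKey}). The closest earlier work here is that of Blum and Liu \cite{BlL}, who find a basis of $H^0(X,L)$ diagonalizing all log canonical places of a log Calabi--Yau pair. Their theorem also says that sections on such a pair behave like monomials, though our proof does not use it.

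\section{Acyclic systems of subvarieties}

We work over an algebraically closed field $k$. Varieties are integral, and subvarieties are closed. Throughout, $X$ is a projective variety of dimension $m\ge1$ with function field $K$, and $L$ is an ample Cartier divisor. We write
\[
V=L^m,\qquad R_j=H^0(X,\O_X(jL))\subseteq K,\qquad h(j)=\dim_kR_j .
\]
When we say that $f\in R_j$ vanishes on a subvariety, we mean that it does so as a section of $\O_X(jL)$. The constant $C_m$ may change from one occurrence to the next.

\begin{definition}
A set $\sC$ of subvarieties $Z\subsetneq X$ is an \emph{acyclic system} if
\[
H^i(X,\I_W(jL))=0\qquad\text{for all } i,j\ge1
\]
whenever $W$ is a finite, possibly empty, union of members of $\sC$ with its reduced structure. We let $N_d(\sC)$ be the number of $d$-dimensional members of $\sC$.

A finite set $\sZ\subseteq\sC$ is \emph{separated in degree $j$} if, for every $Z\in\sZ$, some element of $R_j$ vanishes on all other members of $\sZ$ but not on $Z$.
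\end{definition}

Taking powers of sections shows that a set separated in degree $j$ is separated in every multiple of $j$.

\begin{lemma}\label{LemSep}
The $d$-dimensional members of an acyclic system $\sC$ can be partitioned into sets $\sZ_1,\dots,\sZ_{d+1}$ with $\sZ_j$ separated in degree $j$. Moreover, $N_d(\sC)\le\sum_{j=1}^{d+1}h(j)$.
\end{lemma}

\begin{proof}
Let $\sZ$ be a finite set of $d$-dimensional members, let $Z\in\sZ$, and let $W$ be the union of the other members of $\sZ$. The sheaf $\mathcal F=\I_W/\I_{W\cup Z}$ has support $Z$. For $j\ge1$, acyclicity gives
\[
h^0(\I_W(jL))-h^0(\I_{W\cup Z}(jL))=\chi(\mathcal F(jL)).
\]
The right side is a nonzero polynomial in $j$ of degree $d$, so it is nonzero for some $j\in\{1,\dots,d+1\}$. Place $Z$ in $\sZ_j$ for one such $j$. Then $\sZ_j$ is separated in degree $j$. The separating sections are linearly independent, so $|\sZ_j|\le h(j)$. This bounds $|\sZ|$, and hence we may take $\sZ$ to consist of all $d$-dimensional members.
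\end{proof}

We also need two facts about the Hilbert function. The first is a well known inequality of Matsusaka.

\begin{lemma}\label{LemHilb}
\begin{enumerate}
\item[(i)] $h(j)\le j^mV+m\le(m+1)j^mV$ for all $j\ge1$.
\item[(ii)] Suppose that $H^i(X,\O_X(jL))=0$ for all $i,j\ge1$. Then there is a positive multiple $j$ of $(m+1)!$ with $j\le C_m$ and $h(2j)\le2^{m+1/2}h(j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $j=1$ and $h(1)>0$. Let $Y\subseteq\bP^{h(1)-1}$ be the closure of the image of the rational map given by $|L|$, and put $s=\dim Y$. On the normalized graph of this map, let $H$ be the pullback of a hyperplane. There $L$ and $H$ are nef, $L-H$ is effective, and $L$ is ample over $Y$. Hence
\[
V\ge L^{m-s}\cdot H^s\ge\deg Y\ge h(1)-s,
\]
where the last inequality holds because $Y$ is nondegenerate.

(ii) Put $j_0=(m+1)!$. For $j\ge1$, the function $h(j)$ is a polynomial with leading term $Vj^m/m!$, so its $m$-th finite difference is $V$. Also $h(j)\le h(j_0)$ when $j$ divides $j_0$. Thus
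\[
V\le2^m\max_{1\le j\le m+1}h(j)\le2^mh(j_0).
\]
By (i), $h(2^Jj_0)\le(m+1)(2j_0)^m2^{Jm}h(j_0)$ for every $J\ge 0$. Choose $J=J(m)$ with $2^{J/2}>(m+1)(2j_0)^m$. Then one of the numbers $j=2^ij_0$, $0\le i<J$, has the required property.
\end{proof}

\begin{example}[Sharpness]\label{ExToric}
Let $m\ge2$. Let $\psi:\bR\to\bR$ satisfy $\psi(i)=i^2$ for $i\in\bZ$ and be affine between consecutive integers. For an integer $\rho\ge1$, consider the lattice polytope
\[
P=\Big\{(x,t)\in[0,\rho]^{m-1}\times\bR\ \Big|\ \sum_i\psi(x_i)\le t\le m\rho^2\Big\}.
\]
Subdivide $[0,\rho]^{m-1}$ into unit cubes. The graph of $\sum\psi(x_i)$ over any face of this subdivision is a face of $P$. So $P$ has at least $\rho^{m-1}$ faces of each dimension $d<m$.

The associated polarized toric variety has $V=m!\vol(P)\le C_m\rho^{m+1}$, and hence $h(j)\le C_m\rho^{m+1}$ for $j\le m$. Its proper orbit closures are log canonical centers of the toric boundary. In characteristic $p$ they are compatible with the toric splitting. Thus the exponent $\alpha$ is optimal in Theorems \ref{ThmMain}, \ref{ThmSplit} and \ref{ThmLC}.
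\end{example}

\begin{example}[Acyclicity is not enough]
Let $X=\bP^m$ and let $L$ have degree $t$. A set of $\binom{t+m}{m}$ general points is an acyclic system, and its size is at least $V/m!$.
\end{example}

\section{A valuative condition}

Let $\nu:K^\times\to\Gamma$ be a valuation, of any rank, which is trivial on $k$ and has residue field $k$. We set $\nu(0)=\infty$. The value group $\Gamma$ is torsion free of rational rank at most $m$. Convex hulls of subsets of $\Gamma$ are always taken in $\Gamma\otimes_\bZ\bR$. Put
\[
A_j=\nu(R_j\setminus\{0\}).
\]
Elements with distinct values are linearly independent. Since the residue field is $k$, two elements with the same value have a nontrivial linear combination of larger value. Therefore
\begin{equation}\label{EqValues}
|A_j|=h(j)\qquad\text{and}\qquad A_j+A_j\subseteq A_{2j}.
\end{equation}

\begin{definition}\label{DefAdapted}
Let $\sC$ be an acyclic system.
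\begin{enumerate}
\item We call $\nu$ \emph{adapted} to $\sC$ if the following holds for all $j,\ell\ge1$. Given nonzero $f\in R_j$ and $g\in R_{\ell j}$ with $\nu(g)=\ell\nu(f)$, there is $f'\in R_j$ such that $\nu(f-f')>\nu(f)$, and such that $f'$ vanishes on each member of $\sC$ on which $f$ or $g$ vanishes.
\item We call $\nu$ \emph{saturated} if the following holds for all $j\ge1$ and $u_1,\dots,u_N\in A_j$. Suppose that
\[
u=\sum c_iu_i=\sum t_iu_i,\qquad c_i\in\bZ,\quad t_i\in\bQ_{>0},\quad\sum c_i=\sum t_i=1 .
\]
Then $u\in A_j$.
\end{enumerate}
\end{definition}

Condition (2) says that $A_j$ contains those points of the affine lattice generated by the $u_i$ which lie in the relative interior of their convex hull.

A finite subset of $\Gamma$ is \emph{in convex position} if each of its elements is a vertex of its convex hull. Equivalently, it admits no relation $\ell u=u_1+\dots+u_\ell$ with $\ell\ge1$ and all $u_i\ne u$.

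\begin{proposition}\label{PropConvex}
Let $\nu$ be adapted to $\sC$, and let $\sZ\subseteq\sC$ be separated in degree $j$. Then $A_j$ contains $|\sZ|$ distinct points in convex position.
\end{proposition}

\begin{proof}
For $Z\in\sZ$, consider the elements of $R_j$ which vanish on all other members of $\sZ$ but not on $Z$. Since $A_j$ is finite, we can choose one of them, $f_Z$, with largest value. Put $u_Z=\nu(f_Z)$.

Suppose that $\ell u_Z=u_{Z_1}+\dots+u_{Z_\ell}$ with all $Z_i\in\sZ\setminus\{Z\}$. The section $g=f_{Z_1}\cdots f_{Z_\ell}$ vanishes on $Z$ and has value $\ell\nu(f_Z)$. Adaptedness gives $f'\in R_j$ which vanishes on every member of $\sZ$ and satisfies $\nu(f_Z-f')>\nu(f_Z)$. But $f_Z-f'$ vanishes on all other members of $\sZ$ and not on $Z$. This contradicts the choice of $f_Z$.

So no such relation exists. The case $\ell=1$ shows that the $u_Z$ are distinct, and the general case shows that they are in convex position.
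\end{proof}

\section{The main technical result}

We recall three results on lattice points. A \emph{progression} of dimension $s$ and size $\ell_1\cdots\ell_s$ in an abelian group is the image of the box $\prod_{i=1}^s\{0,\dots,\ell_i-1\}$ under an affine map from $\bZ^s$. The \emph{lattice width} of a convex body in $\bR^s$ is the least length of its image under a nonzero integral linear form.

\begin{theorem}\label{ThmLattice}
\begin{enumerate}
\item[(a)] \textup{(Andrews \cite{And})} An $s$-dimensional polytope $Q\subseteq\bR^s$ with vertices in $\bZ^s$, where $s\ge2$, has at most $C_s\vol(Q)^{(s-1)/(s+1)}$ vertices.
\item[(b)] \textup{(Freiman--Bilu; the main theorem of \cite{GT} with $\varepsilon=1/4$)} Let $A$ be a finite nonempty subset of a torsion free abelian group with $|A+A|\le2^{m+1/2}|A|$. Then $A$ is covered by at most $C_m$ progressions of dimension at most $m$ and size at most $|A|$.
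\item[(c)] \textup{(Khinchine's flatness theorem; see \cite{KL})} There is a constant $w_s$ such that every convex body in $\bR^s$ of lattice width greater than $w_s$ contains a point of $\bZ^s$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{LemDoubling}
Let $A\subseteq\Gamma$ be finite and nonempty with $|A+A|\le2^{m+1/2}|A|$. If $U\subseteq A$ is in convex position, then $|U|\le C_m|A|^\alpha$.
\end{lemma}

\begin{proof}
By Theorem \ref{ThmLattice}(b), we may assume that $U$ lies in one progression of dimension at most $m$ and size at most $|A|$. Lift each point of $U$ to the corresponding box. The lifts are in convex position, because an affine map preserves the relations $\ell u=u_1+\dots+u_\ell$.

Let $s\le m$ be the dimension of their affine span. If $s\le1$, then $|U|\le2$. Otherwise, choose a projection to $s$ of the coordinates which is injective on this span. The images of the lifts are the vertices of an $s$-dimensional lattice polytope. It lies in a box of volume at most $|A|$. Now apply Theorem \ref{ThmLattice}(a), noting that $(s-1)/(s+1)\le\alpha$.
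\end{proof}

The next proof combines Andrews' theorem with flatness, following the approach to quantitative Helly numbers in \cite{AGPSW}.

\begin{lemma}\label{LemSaturated}
If $\nu$ is saturated and $U\subseteq A_j$ is in convex position, then $|U|\le C_m|A_j|^\alpha$.
\end{lemma}

\begin{proof}
We may assume that $U\ne\emptyset$. Let $Q$ be its convex hull. We use induction on $s=\dim Q\le m$, the case $s\le1$ being clear. Identify the affine span of $Q$ with $\bR^s$ so that the centroid of $Q$ is the origin and the affine lattice $\Lambda$ generated by $U$ is a translate of $\bZ^s$. We have the classical inclusion $-Q\subseteq sQ$.

If $Q$ has lattice width at most $2sw_s$, then $U$ lies in at most $2sw_s+1$ hyperplanes, and induction applies to each of them.

Otherwise, Theorem \ref{ThmLattice}(c) applies to all translates of $\frac1{2s}Q$, so this body surjects onto $\bR^s/\bZ^s$. It therefore contains a measurable fundamental domain $\Phi$, of volume one. Each $x\in\frac14Q$ lies in $\lambda+\Phi$ for some $\lambda\in\Lambda$, and then
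\[
\lambda\in\tfrac14Q-\tfrac1{2s}Q\subseteq\tfrac34Q .
\]
Such a $\lambda$ is interior to $Q$, so it belongs to $A_j$ by saturation. Hence $\vol(\frac14Q)\le|A_j|$, and Theorem \ref{ThmLattice}(a) finishes the proof.
\end{proof}

\begin{theorem}\label{ThmMain}
Let $\sC$ be an acyclic system on $(X,L)$ which admits an adapted valuation $\nu$.
\begin{enumerate}
\item[(a)] $|\sC|\le C_mV^\alpha$.
\item[(b)] If $\nu$ is also saturated, then $N_d(\sC)\le C_m\sum_{j=1}^{d+1}h(j)^\alpha$ for every $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Fix $d<m$, and take $j$ as in Lemma \ref{LemHilb}(ii). By \eqref{EqValues},
\[
|A_j+A_j|\le h(2j)\le2^{m+1/2}|A_j| .
\]
Each of the sets $\sZ_1,\dots,\sZ_{d+1}$ of Lemma \ref{LemSep} is separated in degree $j$, since $(m+1)!$ divides $j$. By Proposition \ref{PropConvex} and Lemma \ref{LemDoubling}, each has at most $C_mh(j)^\alpha$ elements. As $j\le C_m$, Lemma \ref{LemHilb}(i) gives $h(j)\le C_mV$. Now sum over these sets and over $d$.

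(b) Apply Proposition \ref{PropConvex} and Lemma \ref{LemSaturated} to each $\sZ_j$ in its own degree $j$.
\end{proof}

\section{Compatibly split subvarieties}

In this section $k$ has characteristic $p>0$, and $X$ need not be normal.

\begin{definition}[see \cite{BK}]
A \emph{Frobenius splitting} of $X$ is an $\O_X$-linear map $\theta:F^e_*\O_X\to\O_X$ with $\theta(1)=1$, for some $e\ge1$. A closed subscheme $Z$ is \emph{compatibly split} if $\theta(F^e_*\I_Z)\subseteq\I_Z$.
\end{definition}

\begin{definition}
A \emph{compatible flag} for $\theta$ is a chain $X=Z_m\supset\dots\supset Z_0$ of compatibly split subvarieties such that $\dim Z_i=i$ and $Z_i$ is regular at the generic point of $Z_{i-1}$.
\end{definition}

Put $q=p^e$. At the generic point, $\theta$ is an additive map $K\to K$ with $\theta(x^qy)=x\theta(y)$. By the projection formula it maps $R_{qj}$ to $R_j$, and it preserves vanishing on any compatibly split subvariety. The iterates of $\theta$ have the same properties, with $q$ replaced by its powers.

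\begin{proposition}\label{PropSplit}
The compatibly split subvarieties $Z\subsetneq X$ form an acyclic system $\sC$. If $\theta$ has a compatible flag, then there is a saturated valuation adapted to $\sC$.
\end{proposition}

\begin{proof}
A finite union $W$ of members of $\sC$ is compatibly split. So $H^i(X,\I_W(jL))$ embeds in $H^i(X,\I_W(q^ajL))$ for every $a\ge1$, and Serre vanishing gives acyclicity. This is the argument of \cite[Theorem 1.2.8]{BK}.

Given a compatible flag, define valuation rings $O_i\subseteq k(Z_i)$ as follows. Put $O_0=k$, and let $O_i$ be the preimage of $O_{i-1}$ under the residue map $\O_{Z_i,Z_{i-1}}\to k(Z_{i-1})$ of the discrete valuation ring $\O_{Z_i,Z_{i-1}}$. The splitting induced on $Z_i$ preserves this local ring, and it reduces to the splitting induced on $Z_{i-1}$. By induction, it preserves the maximal ideal of $O_i$. The valuation $\nu$ of $O_m$ therefore has residue field $k$. Since $\theta(1)=1$, it satisfies
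\begin{equation}\label{EqUnit}
\nu(\varphi-1)>0\quad\Longrightarrow\quad\nu(\theta(\varphi)-1)>0 .
\end{equation}
The same holds for the iterates of $\theta$, so we may take $q$ as large as we wish.

Let $f$ and $g$ be as in Definition \ref{DefAdapted}(1). After scaling $g$ by a constant, $\varphi=g/f^\ell$ satisfies $\nu(\varphi-1)>0$. Take $q>\ell$ and put
\[
f'=\theta(f^{q-\ell}g)=f\,\theta(\varphi)\in R_j .
\]
This section vanishes on each member of $\sC$ on which $f$ or $g$ vanishes. By \eqref{EqUnit}, $\nu(f-f')>\nu(f)$. Thus $\nu$ is adapted.

Now let $u,u_i,c_i,t_i$ be as in Definition \ref{DefAdapted}(2), and choose $f_i\in R_j$ with $\nu(f_i)=u_i$. Let $\ell$ be a common denominator of the $t_i$, and write $q=a\ell+b$ with $0\le b<\ell$. For large $q$, the integers $e_i=a\ell t_i+bc_i$ are positive. They satisfy $\sum e_i=q$ and $\sum e_iu_i=qu$. Put $g=\prod f_i^{e_i}\in R_{qj}$ and $x=\prod f_i^{c_i}\in K$. After scaling $g$, we have $\nu(g/x^q-1)>0$. By \eqref{EqUnit}, the section $\theta(g)=x\,\theta(g/x^q)\in R_j$ has value $u$. Thus $\nu$ is saturated.
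\end{proof}

\begin{theorem}\label{ThmSplit}
Let $\theta$ be a Frobenius splitting of an $m$-dimensional projective variety $X$, and let $L$ be an ample Cartier divisor. For $d<m$, let $N_d$ be the number of compatibly split subvarieties of dimension $d$. Then $N_d\le\sum_{j=1}^{d+1}h^0(X,jL)$. If $\theta$ has a compatible flag, then
\[
\sum_{d<m}N_d\le C_m(L^m)^\alpha
\qquad\text{and}\qquad
N_d\le C_m\sum_{j=1}^{d+1}h^0(X,jL)^\alpha .
\]
\end{theorem}

\begin{proof}
Combine Proposition \ref{PropSplit} with Lemma \ref{LemSep} and Theorem \ref{ThmMain}.
\end{proof}

\begin{remark}
The flag served only to produce a valuation with residue field $k$ whose maximal ideal is preserved by $\theta$. Any such valuation gives the same conclusions.
\end{remark}

\begin{remark}\label{RemQuestion}
The bound $N_d\le\binom{h^0(X,L)}{d+1}$ can fail when $L$ is merely ample. Let $E$ be an ordinary elliptic curve. Give $X=E\times\bP^1$ the product of the splitting of $E$ and the toric splitting of $\bP^1$. Let $L$ be the exterior product of divisors of degree one. Then $h^0(X,L)=2$, but the two curves $E\times\{0\}$ and $E\times\{\infty\}$ are compatibly split, while $\binom22=1$.
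\end{remark}

\section{Log canonical centers}

In this section $k$ has characteristic zero. Results cited over the complex numbers hold over $k$ by the Lefschetz principle.

\begin{notation}
Let $(X,\Delta)$ be a \emph{log Calabi--Yau pair}. This means that $X$ is normal and projective, $\Delta$ is an effective $\bQ$-divisor, $K_X+\Delta\sim_\bQ0$, and the pair is log canonical. For a projective log resolution $\pi:Y\to X$ we write
\[
K_Y+B=\pi^*(K_X+\Delta),\qquad B=\sum_Pb_PP,\qquad T=\sum_{b_P=1}P .
\]
Here $P$ runs over all prime divisors of $Y$, and $b_P\le1$. A \emph{stratum} of $T$ is an irreducible component of an intersection of components of $T$. The \emph{log canonical centers} are the images of the components of $T$, as $Y$ varies. They are finite in number, so they all occur in this way on any sufficiently high $Y$.
\end{notation}

We use the following known results.

\begin{theorem}\label{ThmKnown}
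\begin{enumerate}
\item[(a)] \textup{(\cite[Theorem 4.4]{Am1}, \cite[Theorem 2.2]{Fu1})} If $W$ is a reduced, possibly empty, union of log canonical centers and $H$ is an ample Cartier divisor, then $H^i(X,\I_W(H))=0$ for $i>0$.
\item[(b)] \textup{(\cite[proof of Lemma 2.3]{BLX}; see also \cite[Section 2.2]{BlL})} On any log resolution, the nontrivial real valuations of log discrepancy zero for $(X,\Delta)$ are exactly the valuations which, at the generic point of a stratum of $T$, are monomial with positive weights in the local equations of the components of $T$.
\item[(c)] \textup{(Injectivity, after Esnault--Viehweg; \cite[Theorem 2.3]{Am2}, \cite[Theorem 1.4]{Fu2})} Let $Y$ be smooth and projective. Let $\Theta$ be a $\bQ$-divisor with simple normal crossing support and coefficients in $[0,1]$. If $M\sim_\bQ K_Y+\Theta$ is an integral divisor and $D$ is an effective integral divisor with $\Supp D\subseteq\Supp\Theta$, then $H^i(Y,\O_Y(M))\to H^i(Y,\O_Y(M+D))$ is injective for all $i$.
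\end{enumerate}
\end{theorem}

By (a), the log canonical centers form an acyclic system $\sC$. We assume from now on that $\sC\ne\emptyset$.

\begin{definition}\label{DefMax}
Let $r$ be the largest rational rank of a real valuation of log discrepancy zero. By Theorem \ref{ThmKnown}(b), on every log resolution $r$ is the largest number of components of $T$ having a common point. The pair has \emph{maximal boundary} if $r=m$.
\end{definition}

Fix a real valuation $v$ of log discrepancy zero and rational rank $r$. On every log resolution, its center is a stratum $S$ of codimension $r$. If $T_1,\dots,T_r$ are the components of $T$ containing $S$, then the weights $v(T_i)$ are linearly independent over $\bQ$. By the maximality of $r$, no other component of $T$ meets $S$.

Call a $\bQ$-divisor $G=\sum g_PP$ on $Y$ a \emph{perturbation} if it satisfies the following conditions:
\begin{itemize}
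\item $G=\tau\dv(\varphi)$ for some $\tau\in\bQ_{>0}$ and $\varphi\in K^\times$ with $v(\varphi)=0$;
\item $\Supp B\cup\Supp G$ has simple normal crossings;
\item $b_P+g_P\notin\bZ$ whenever $g_P\ne0$.
\end{itemize}
By the second condition, the $T_i$ are the only components of $\Supp B\cup\Supp G$ containing $S$. Hence $\sum g_{T_i}v(T_i)=\tau v(\varphi)=0$, and all $g_{T_i}$ are zero. Thus every perturbation satisfies
\begin{equation}\label{EqMiss}
S\not\subseteq\Supp G .
\end{equation}

The function $a$ in the next lemma plays the role of $\theta(\varphi)$ in Proposition \ref{PropSplit}.

\begin{lemma}\label{LemKey}
Let $G$ be a perturbation such that every $P$ with $b_P+g_P>1$ is disjoint from $S$. Put
\[
\mu_P=\begin{cases}0&\text{if $b_P=1$ and $g_P=0$,}\\ \lfloor b_P+g_P\rfloor&\text{otherwise.}\end{cases}
\]
Then there is $a\in K$ with $v(a-1)>0$ and $\ord_P(a)\ge\mu_P$ for every prime divisor $P$ of $Y$.
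\end{lemma}

\begin{proof}
If $r=1$, put $E=S$. If $r>1$, replace $Y$ by its blowup along $S$ and $G$ by its pullback, and let $E$ be the exceptional divisor. It suffices to prove the conclusion on this blowup. In both cases $b_E=1$ and $v(E)>0$, and $g_E=0$ by \eqref{EqMiss}. So $G$ is still a perturbation. By hypothesis, $E$ is disjoint from every $P$ with $b_P+g_P>1$.

Define
\[
M=-\sum_P\mu_PP,\qquad\Theta=B+G+M,\qquad D=\sum_{\mu_P>0}\mu_PP .
\]
The coefficient of $P$ in $\Theta$ is $1$ if $b_P=1$ and $g_P=0$. Otherwise it is the fractional part of $b_P+g_P$. Thus $\Theta-E$ has coefficients in $[0,1]$ and simple normal crossing support. Since $K_Y+B$ and $G$ are $\bQ$-linearly trivial,
\[
M-E\sim_\bQ K_Y+(\Theta-E).
\]
If $\mu_P>0$, then $g_P\ne0$, so $b_P+g_P$ is a non-integer greater than $1$. Hence $\Supp D\subseteq\Supp(\Theta-E)$ and $D\cap E=\emptyset$. Consider the commutative diagram with exact rows
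\[
\begin{array}{ccccc}
H^0(Y,M)&\longrightarrow&H^0(E,M|_E)&\longrightarrow&H^1(Y,M-E)\\
\downarrow&&\downarrow&&\downarrow\\
H^0(Y,M+D)&\longrightarrow&H^0(E,(M+D)|_E)&\longrightarrow&H^1(Y,M+D-E).
\end{array}
\]
The middle vertical map is an isomorphism because $D\cap E=\emptyset$. The right vertical map is injective by Theorem \ref{ThmKnown}(c).

As $M+D\ge0$, the function $1$ lies in $H^0(Y,M+D)$. Let $\sigma\in H^0(E,M|_E)$ correspond to its restriction. Then $\sigma$ maps to zero in $H^1(Y,M+D-E)$, and hence in $H^1(Y,M-E)$. So $\sigma$ lifts to some $a\in H^0(Y,M)$. This means that $\ord_P(a)\ge\mu_P$ for all $P$, and that $a-1\in H^0(Y,M+D-E)$.

Finally, apply \eqref{EqMiss} on the present model. Every component of $\Supp B\cup\Supp G$ containing the center of $v$ has $b_P=1$ and $g_P=0$. So no component of $M+D$ contains this center, and $v(a-1)\ge v(E)>0$.
\end{proof}

The residue field of $v$ is the function field $k(S)$. Compose $v$ with a valuation of $k(S)$ having residue field $k$, for example one defined by local coordinates at a smooth point. We obtain a valuation $\nu$ of $K$ with residue field $k$ such that
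\[
\nu(x)=0\ \Longrightarrow\ v(x)=0,\qquad\qquad v(x)>0\ \Longrightarrow\ \nu(x)>0 .
\]
If $r=m$, then $S$ is a point and $\nu=v$.

\begin{proposition}\label{PropLC}
The valuation $\nu$ is adapted to $\sC$. If $r=m$, it is also saturated.
\end{proposition}

\begin{proof}
We identify prime divisors of $X$ with their strict transforms on $Y$. For these divisors, $b_P\ge0$.

\emph{Adaptedness.} Let $f$ and $g$ be as in Definition \ref{DefAdapted}(1), and put $\varphi=g/f^\ell$. Then $v(\varphi)=0$. Choose $Y$ so that $\Supp B\cup\Supp\dv(\varphi)$ has simple normal crossings, and so that every member of $\sC$ is the image of a component of $T$.

For small rational $\varepsilon>0$, the divisor $G=\varepsilon\dv(\varphi)$ is a perturbation. The divisors with $b_P+g_P>1$ are the components of $T$ along which $\varphi$ vanishes. They do not contain $S$, by \eqref{EqMiss}, so they are disjoint from $S$. Let $a$ be given by Lemma \ref{LemKey}, and put $f'=af$. Then $\nu(f-f')>\nu(f)$.

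For a prime divisor $P$ of $X$, we have $\mu_P\ge0$ unless $b_P=0$ and $\ord_P(\varphi)<0$. In that case $\mu_P=-1$, and the section $f$ vanishes along $P$ because $g/f^\ell$ has a pole there. Since $X$ is normal, it follows that $f'\in R_j$.

Let $Z\in\sC$, and write $Z=\pi(P)$ with $P$ a component of $T$. A section vanishes on $Z$ exactly when its pullback vanishes along $P$. We have $\mu_P\ge0$, so $f'$ vanishes on $Z$ if $f$ does. If $g$ vanishes on $Z$ and $f$ does not, then $\ord_P(\varphi)>0$ and $\mu_P=1$. So $f'$ vanishes on $Z$ in this case as well.

\emph{Saturation.} Assume that $r=m$. Let $u,u_i,c_i$ be as in Definition \ref{DefAdapted}(2), and choose $f_i\in R_j$ with $v(f_i)=u_i$. Choose $Y$ so that the union of the supports of $B$ and of the $\dv(f_i)$ has simple normal crossings. Consider the affine space
\[
\Sigma=\Big\{t\in\bQ^N\ \Big|\ \sum t_i=1,\ \sum t_iu_i=u\Big\}.
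\]
It contains $c=(c_i)$. Its points with positive coordinates form a bounded open subset $\Sigma^+$, which is nonempty by assumption. For $t\in\Sigma$, put
\[
G=\sum_i(t_i-c_i)\dv(f_i).
\]
Clearing denominators shows that $G=\tau\dv(\varphi)$ with $v(\varphi)=0$. Each coefficient $g_P$ is an affine function of $t$ which vanishes at $c$, so it is either identically zero or nonconstant. Therefore $G$ is a perturbation for all $t\in\Sigma^+$ outside finitely many proper affine subspaces of $\Sigma$. Fix such a $t$.

Since $S$ is a point, \eqref{EqMiss} shows that the hypothesis of Lemma \ref{LemKey} holds. Let $a$ be the resulting function, and put $f=a\prod f_i^{c_i}$. Then $v(f)=u$.

It remains to show that $f\in R_j$. Let $P$ be a prime divisor of $X$, and let $o_i\ge0$ be the order of the section $f_i$ along $P$. Since $\sum(t_i-c_i)=0$, we have $g_P=\sum(t_i-c_i)o_i$. Also $\mu_P\ge\lfloor g_P\rfloor$. So the order along $P$ of $f$, as a rational section of $\O_X(jL)$, is at least
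\[
\Big\lfloor\sum(t_i-c_i)o_i\Big\rfloor+\sum c_io_i=\Big\lfloor\sum t_io_i\Big\rfloor\ge0 .
\]
Hence $f\in R_j$ and $u\in A_j$.
\end{proof}

\begin{theorem}\label{ThmLC}
Let $(X,\Delta)$ be a log Calabi--Yau pair of dimension $m$ in characteristic zero, and let $L$ be an ample Cartier divisor.
\begin{enumerate}
\item[(a)] $(X,\Delta)$ has at most $C_m(L^m)^\alpha$ log canonical centers.
\item[(b)] If $(X,\Delta)$ has maximal boundary, then at most $C_m\sum_{j=1}^{d+1}h^0(X,jL)^\alpha$ of them have dimension $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that there is at least one center. By Theorem \ref{ThmKnown}(a) and Proposition \ref{PropLC}, the hypotheses of Theorem \ref{ThmMain} are satisfied.
\end{proof}

\begin{remark}
Part (a) holds for every projective log canonical pair with $-(K_X+\Delta)$ semiample, and in particular for log Fano pairs. Indeed, adding a general effective divisor $\bQ$-linearly equivalent to $-(K_X+\Delta)$ gives a log Calabi--Yau pair, and every log canonical center remains one.
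\end{remark}

\begin{remark}
Irreducibility is essential: a cycle of $V$ lines has degree $V$ and has $V$ nodes. In general, let $(X,\Delta)$ be a projective semi-log canonical pair with $K_X+\Delta\sim_\bQ0$ and with $c$ irreducible components. Its centers are the images of the log canonical centers of the normalization, where the conductor is added to the boundary. Applying (a) to each component and using H\"older's inequality, we see that there are at most $C_m\,c^{2/(m+1)}(L^m)^{(m-1)/(m+1)}$ of them.
\end{remark}

\begin{thebibliography}{AGPSW}

\bibitem[Am1]{Am1} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003), 214--233.

\bibitem[Am2]{Am2} F.~Ambro, \emph{An injectivity theorem}, Compos. Math. \textbf{150} (2014), 999--1023.

\bibitem[And]{And} G.~E. Andrews, \emph{A lower bound for the volume of strictly convex bodies with many boundary lattice points}, Trans. Amer. Math. Soc. \textbf{106} (1963), 270--279.

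\bibitem[AGPSW]{AGPSW} G.~Averkov, B.~Gonz\'alez Merino, I.~Paschke, M.~Schymura and S.~Weltge, \emph{Tight bounds on discrete quantitative Helly numbers}, Adv. in Appl. Math. \textbf{89} (2017), 76--101.

\bibitem[BaL]{BaL} I.~B\'ar\'any and D.~G. Larman, \emph{The convex hull of the integer points in a large ball}, Math. Ann. \textbf{312} (1998), 167--181.

\bibitem[BlL]{BlL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.

\bibitem[BLX]{BLX} H.~Blum, Y.~Liu and C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022), 2753--2797.

\bibitem[BK]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. \textbf{231}, Birkh\"auser, 2005.

\bibitem[Fu1]{Fu1} O.~Fujino, \emph{Non-vanishing theorem for log canonical pairs}, J. Algebraic Geom. \textbf{20} (2011), 771--783.

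\bibitem[Fu2]{Fu2} O.~Fujino, \emph{Injectivity theorems}, Adv. Stud. Pure Math. \textbf{74} (2017), 131--157; arXiv:1303.2404.

\bibitem[GT]{GT} B.~Green and T.~Tao, \emph{Compressions, convex geometry and the Freiman--Bilu theorem}, Q. J. Math. \textbf{57} (2006), 495--504.

\bibitem[Hel]{Hel} S.~Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997), 201--216.

\bibitem[HW]{HW} C.~Huneke and K.-i.~Watanabe, \emph{Upper bound of multiplicity of $F$-pure rings}, Proc. Amer. Math. Soc. \textbf{143} (2015), 5021--5026.

\bibitem[KL]{KL} R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988), 577--602.

\bibitem[KK]{KK} K.~Kaveh and A.~G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012), 925--978.

\bibitem[Knu]{Knu} A.~Knutson, \emph{Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.

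\bibitem[KM]{KM} S.~Kumar and V.~B. Mehta, \emph{Finiteness of the number of compatibly split subvarieties}, Int. Math. Res. Not. (2009), 3595--3597.

\bibitem[LM]{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem[Sch]{Sch} K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory \textbf{3} (2009), 907--950.

\bibitem[ST]{ST} K.~Schwede and K.~Tucker, \emph{On the number of compatibly Frobenius split subvarieties, prime $F$-ideals, and log canonical centers}, Ann. Inst. Fourier \textbf{60} (2010), 1515--1531.

\end{thebibliography}

\end{document}
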